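\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Stable ergodicity and dominated splittings]{Smooth density of stable ergodicity for dominated splittings in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
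We prove that stable ergodicity is $C^\infty$ dense among the volume preserving diffeomorphisms of a closed three-manifold that admit a dominated splitting. No assumption is made on the manifold, the isotopy class or the Lyapunov exponents.
\end{abstract}

\maketitle

\section{Introduction}

Pugh and Shub \cite{PS} conjectured that stable ergodicity is $C^r$ dense, for $r>1$, among volume preserving diffeomorphisms that are partially hyperbolic of type $E^s\oplus E^c\oplus E^u$. In dimension three this was proved by F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz and Ures \cite{RHU}. Strong partial hyperbolicity is not necessary for stable ergodicity, as Tahzibi \cite{Ta} showed. What $C^1$ stable ergodicity does require is a dominated splitting \cite{AM}. Avila, Crovisier and Wilkinson \cite{ACW}, who proved the $C^1$ version of the Pugh--Shub conjecture, conjectured that a dominated splitting is also sufficient, up to a $C^1$ small perturbation.

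In dimension three, a conservative diffeomorphism with a dominated splitting is weakly partially hyperbolic. Andersson and Gan \cite{AG} proved transitivity for such maps on $\T^3$ when they are isotopic to a linear Anosov automorphism through weakly partially hyperbolic diffeomorphisms, and they proposed the study of stable ergodicity in the weakly partially hyperbolic class. For strongly partially hyperbolic maps in these isotopy classes, ergodicity is now known \cite{HU, GS}. Outside strong partial hyperbolicity, the criteria we know of rely on nonzero Lyapunov exponents together with a further assumption or a $C^1$ perturbation \cite{An, Ob, NRH, NORH}.

Here we prove the analogue of the theorem of \cite{RHU} for all dominated splittings in dimension three. On every closed three-manifold, a $C^\infty$ open and dense set of conservative diffeomorphisms with a dominated splitting consists of ergodic maps.

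Three difficulties arise that are absent from \cite{RHU}. There is no stable foliation, but only Pesin stable curves, defined almost everywhere and of uncontrolled size. The center exponent may vanish, and we do not remove it by perturbation. Finally, there is no center bunching, so the argument of Burns and Wilkinson \cite{BW} does not transport density points along unstable leaves. We deal with the first difficulty through an open and dense condition on smooth covector fields along unstable curves. We deal with the other two through a version of the Hopf argument, Theorem \ref{hopf}, which needs no genericity and allows a zero exponent.

Smoothness is essential to the proof. The stability we obtain is with respect to smooth perturbations that are $C^r$ small for some large $r$, and not with respect to $C^1$ small ones. We also do not decide whether \emph{every} diffeomorphism considered in \cite{AG} is ergodic.

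Several ideas come from earlier work. Our condition is a relative of expansion on average, used for ergodicity by Dolgopyat and Krikorian \cite{DK}, recently by DeWitt, Dolgopyat and Zhang \cite{DDZ} for random systems, and by Cooper \cite{Co} for partially hyperbolic maps with two dimensional center; see also \cite{COSY}. Measuring non-integrability by the failure of a bundle to be smooth along leaves follows Tsujii and Zhang \cite{TZ}. The perturbation argument is in the spirit of Tsujii \cite{Ts} and of Kaloshin and Hunt \cite{KH}. We also use polynomial approximation as in Yomdin \cite{Yo}, a growth lemma of the kind found in \cite{CM}, and the idea of Moore's triod theorem \cite{Mo}.

\section{The result}

Let $M$ be a closed connected three-manifold with a smooth probability volume $m$. Denote by $\Diff^\infty_m(M)$ the space of smooth diffeomorphisms preserving $m$, with the $C^\infty$ topology. A continuous invariant splitting $TM=E\oplus F$ into nonzero bundles is \emph{dominated} for $f$ if, for some $n\geq1$,
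\[
\|Df^n_{\vert E_x}\|\,\|(Df^n_{\vert F_x})^{-1}\|<\tfrac12\qquad\text{for all }x\in M .
\]
The maps with a dominated splitting form an open set $\cD\subset\Diff^\infty_m(M)$. We call $f$ \emph{stably ergodic} if all maps in some neighborhood of $f$ in $\Diff^\infty_m(M)$ are ergodic with respect to $m$.

\begin{theorem}\label{main}
The stably ergodic diffeomorphisms are open and dense in $\cD$.
\end{theorem}

Domination and preservation of volume force $F$ to be volume expanded and $E$ to be volume contracted. After replacing $f$ by $f^{-1}$ if necessary, we may therefore write the splitting as $E^{cs}\oplus E^u$, with $E^u$ one dimensional and uniformly expanded. Let $\lambda^s\leq\lambda^c<\lambda^u$ be the Lyapunov exponents of a regular point $x$. Then $\lambda^s<0$. If $\lambda^s<\lambda^c$, the exponent $\lambda^s$ has a one dimensional Pesin manifold $W^{ss}(x)$, which we call the \emph{stable curve} of $x$.

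\begin{theorem}\label{hopf}
Let $g\in\Diff^\infty_m(M)$ have a dominated splitting $E^{cs}\oplus E^u$ with $\dim E^u=1$. There is a set $\cR$ of full volume with the following property. If two points of $\cR$ have stable curves that meet a common unstable leaf, then they have the same Birkhoff averages for every continuous function.
\end{theorem}

The common leaf in Theorem \ref{hopf} is arbitrary. It need not be typical in any sense, so it can be produced by a topological argument.

\section{Some preliminaries}\label{preliminaries}

Fix $f\in\cD$ with $\dim E^u=1$. Using an adapted metric \cite{Go}, choose $0<\chi<\Lambda$, a narrow cone field $\cC$ around $E^u$, and a $C^2$ neighborhood $\cU$ of $f$ in $\Diff^\infty_m(M)$ with the following properties. Every $g\in\cU$ preserves $\cC$, expands its vectors by at least $e^\chi$, and satisfies, at every point,
\begin{equation}\label{adapted}
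\|Dg^{\pm1}\|\leq e^\Lambda,\qquad \|Dg_{\vert E^{cs}}\|\leq e^{-\chi}\|Dg_{\vert E^u}\| .
\end{equation}

We use the following standard facts \cite{HPS, BDV, PSW}, with constants uniform in $\cU$.
\begin{itemize}
\item The bundle $E^u$ is tangent to a foliation with smooth leaves. Bounds on the derivatives of $g$ give bounds on the derivatives of the leaves, and on those of the backward iterates of $g$ along them.
\item The bundles and the unstable holonomies are $\alpha$-H\"older for some $\alpha>0$. The holonomies are absolutely continuous with bounded Jacobian.
\item Iterates of curves tangent to $\cC$ with bounded curvature have bounded curvature. The distortion is bounded on every arc whose image has bounded length.
\end{itemize}
We rescale the metric so that unstable segments of length $4$ lie in foliation boxes. An unstable segment of length between $1$ and $2$ is a \emph{unit curve}. Let $C_0$ bound the distortion of backward iterates on unit curves. Derivatives of curves, covectors and matrices are taken in an isometric embedding of $M$ in some $\R^D$.

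Given a continuous function $\varphi$ and a number $c$, let
\begin{equation}\label{defB}
B=\Big\{x:\ \limsup_{n\to\infty}\frac1n\sum_{i<n}\varphi(g^ix)>c\Big\},\qquad B'=M\setminus B .
\end{equation}
Both sets are invariant and contain the stable set of each of their points. The set $B^u$, defined like $B$ with $g^{-1}$ in place of $g$, is a union of unstable leaves and equals $B$ up to a null set. Let $U$ and $U'$ be the largest open sets in which $B$ and $B'$, respectively, have full measure. They are disjoint and invariant, and by absolute continuity they are unions of unstable leaves. Hence
\[
K=M\setminus(U\cup U')=\operatorname{supp}(m_{\vert B})\cap\operatorname{supp}(m_{\vert B'})
\]
is compact, invariant and saturated by unstable leaves. If $g$ is not ergodic, we can choose $B$ with $0<m(B)<1$. Then $K\neq\emptyset$, since $M$ is connected.

We next recall what we need from Pesin theory \cite[Chapters 7 and 8]{BP}. Up to a null set, $\{\lambda^s<\lambda^c\}$ is an increasing union of compact \emph{blocks}. On each block, the Oseledets lines $E^s,E^c$ and the local stable curves vary continuously. The holonomy $h$ along these curves between $C^1$ transversals $\Sigma_1,\Sigma_2$ is absolutely continuous, and its Jacobian is the uniform limit of
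\[
\big|\det Dg^n_{\vert T_y\Sigma_1}\big|\,\big/\,\big|\det Dg^n_{\vert T_{h(y)}\Sigma_2}\big| .
\]
In particular, when $h(y)$ is close to $y$, it is close to the Jacobian of the linear projection along the stable direction. A given null set meets almost every stable curve in a set of zero length.

\begin{lemma}\label{density}
Let $P$ be a block, let $x_k\to x$ in $P$, and let $w_k\to0$. Suppose that, for every $C$, the density of $P\cap B$ in the ball of radius $Cw_k$ about $x_k$ tends to one. Let $\Psi_k:[-1,1]^3\to M$ be such that $w_k^{-1}\exp_{x_k}^{-1}\circ\Psi_k$ converges in $C^1$ to a map whose projection along $E^s_x$ has rank two almost everywhere. Then the Lebesgue measure of $\Psi_k^{-1}(B')$ tends to zero.
\end{lemma}

\begin{proof}
Near a point of rank two, slice the cube into parallel squares whose limit images are embedded and transverse to $E^s_x$. By Fubini's theorem there are flat transverse discs of radius $Cw_k$ near $x_k$ on which the density of $P\cap B$ tends to one. After rescaling by $w_k^{-1}$, the holonomy from such a disc to the image of a square converges to the linear projection, both uniformly and in Jacobian. So the stable curves of $P\cap B$ cover a proportion $1-o(1)$ of the image of each square. These curves lie in $B$.
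\end{proof}

For a covector $\xi$ at $x$, write $\xi_n=\xi\circ(Dg^n_x)^{-1}$. If $\xi\neq0$ annihilates $E^u$, let $L_n=\ker\xi_n\cap E^{cs}$. As $g$ preserves volume, we have, up to bounded factors,
\begin{equation}\label{duality}
\frac{|\xi_n|}{|\xi|}\asymp\|Dg^n_{\vert E^u}\|\,\|Dg^n_{\vert L_0}\|,\qquad
\|(Dg^n)^{-1}\|\asymp\|Dg^n_{\vert E^u}\|\,\|Dg^n_{\vert E^{cs}}\| .
\end{equation}
Given $A\geq1$ and $\tau\leq\infty$, we say that $(x,\xi)$ is \emph{$(A,\tau)$-tempered} if
\begin{equation}\label{tempered}
\|Dg^k_{\vert L_n}\|\geq A^{-1}e^{-\chi(n+k)/1000}\qquad\text{whenever }n,k\geq0,\ n+k\leq\tau .
\end{equation}

\begin{lemma}\label{curves}
For every $A$ there are $\delta,C>0$ such that every $(A,\tau)$-tempered point $x$ is the midpoint of a curve $\sigma:[-\delta,\delta]\to M$, parametrized by length, with the following properties. Its derivative is $C$-Lipschitz, its angle with $E^u$ is at least $1/C$, and
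\[
|(g^n\circ\sigma)'|\leq Ce^{-\chi n/2}\qquad\text{for }0\leq n\leq\tau .
\]
If $\tau=\infty$, this curve is unique up to orientation.
\end{lemma}

\begin{proof}
Put $\chi'=\chi/1000$. On the invariant planes $F_n=L_n\oplus E^u$, the inverse of $Dg^k$ has norm at most $Ce^{\chi'(n+k)}$. By \eqref{duality}, the map induced on $TM/F_n$ has norm at most $Ce^{-\chi k+\chi'(n+k)}$. If $\tau<\infty$, read $g$ in charts along the orbit, and continue the sequence after time $\tau$ by linear maps that are the identity on $F_\tau$ and contract its normal by $e^{-\chi}$.

The usual series for an invariant complement of $F_n$ converges geometrically. It gives a line at angle at least $C^{-1}e^{-2\chi'n}$ from $F_n$, on which $k$ iterates have norm at most $Ce^{-\chi k+3\chi'(n+k)}$. The stable manifold theorem for nonuniformly hyperbolic sequences of maps \cite[Chapter 7]{BP} now gives the curve.
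\end{proof}

The last two lemmas are elementary.

\begin{lemma}\label{whitney}
Let $v:[0,1]\to\R^D$ satisfy $1\leq|v|\leq e^H$ and $|v^{(r)}|\leq1$. Then $[0,1]$ can be cut into at most $C_{r,D}(1+H)$ intervals $I$, on each of which a constant multiple $\tilde v$ of $v$ satisfies $1\leq|\tilde v|\leq2$ and $|\tilde v^{(k)}|\leq|I|^{-k}$ for $1\leq k\leq r$.
\end{lemma}

\begin{proof}
After a bounded subdivision and rescaling, $v$ is as $C^r$ close as we wish to a polynomial $q$ of degree less than $r$. By Markov's inequality, the complex zeros of $\sum q_i^2$ are at distance at least $ce^{-2H}$ from $[0,1]$. For a small $\theta>0$, cut $[0,1]$ into $O(1+H)$ intervals whose length is at most $\theta$ times their distance to these zeros. The function $|q|$ varies by a factor close to one on the $\theta^{-1/2}$-fold enlargement of each interval. Markov's inequality on the enlargement gives the bounds on the derivatives.
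\end{proof}

\begin{lemma}\label{tripod}
Let $a,b:[-1,1]\to\R^2$ be continuous, with $a$ injective. Let $(a_j,b_j)$ and $(a'_j,b'_j)$ be pairs of continuous curves converging uniformly to $(a,b)$, with $a_j(0)=b_j(0)$ and $a'_j(0)=b'_j(0)$. Suppose that, for each $j$, the images of $a_j,b_j$ are disjoint from those of $a'_j,b'_j$. Then $b(s)$ lies in the image of $a$ for all small $s$.
\end{lemma}

As with the intersection lemma in \cite{AG}, the proof is a degree computation.

\begin{proof}
By the Schoenflies theorem we may take $a(t)=(t,0)$. If the conclusion fails, there is $s$, say positive, such that $|b|\leq1/2$ on $[0,s]$ and $b(s)$ is off the horizontal axis. Glue $[-1,1]$ and $[0,s]$ at $0$ to form a tripod $Y$. The three pairs of curves define maps $F,F_j,F_j':Y\to\R^2$.

Let $Z\subset Y\times Y$ consist of the pairs in which one point is the tip of a leg and the other lies in one of the other two legs. This is a circle made of six arcs, and $F(p)-F(q)$ does not vanish on it. Straightening the third leg by a linear homotopy creates no zeros. For a straight tripod with tips $e_1,e_2,e_3$, the resulting loop is homotopic in $\R^2\setminus\{0\}$ to the hexagon with vertices $e_i-e_k$, which winds once around the origin. So $F_j(p)-F'_j(q)$ winds once along $Z$ when $j$ is large. This is impossible, because it has no zeros on the contractible space $Y\times Y$.
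\end{proof}

\section{Covector fields along unstable curves}\label{generic}

Fix $\eps>0$ small. All requirements on $\eps$ will involve only $\chi,\Lambda,\alpha$ and $C_0$. Put
\[
r=\lceil\eps^{-3}\rceil,\qquad C_1=8\Lambda/\chi+2 .
\]
Let $\cB\subset\cU$ be an open neighborhood of $f$ that is bounded in $C^{r+2}$. Let $A_0$ bound the first $r+1$ derivatives of the unstable leaves of all $g\in\cB$, parametrized by length.

Let $N$ be a large integer. A \emph{standard pair} $(\gamma,\xi)$ of length $\ell\leq e^{-\eps N}$ consists of
\begin{itemize}
\item a curve $\gamma:[0,\ell]\to M$ tangent to $\cC$ and parametrized by length, whose first $r+1$ derivatives are bounded by $A_0$;
\item a covector field $\xi$ along $\gamma$ with $1\leq|\xi|\leq2$ and $|\xi^{(k)}|\leq\ell^{-k}$ for $1\leq k\leq r$.
\end{itemize}
We call $g$ \emph{$N$-nondegenerate} if, for every standard pair of length $\ell\geq e^{-2\eps N}$, the set of $t$ such that
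\begin{equation}\label{slow}
|\xi_N(t)|\leq e^{-C_1\eps N}\,\|(Dg^N_{\gamma(t)})^{-1}\|
\end{equation}
has measure at most $\eps\ell$. In words, a smooth covector field grows at nearly the largest possible rate at most points.

\begin{proposition}\label{dense}
Let $\cV$ be a neighborhood of $f$ in $\Diff_m^\infty(M)$. For every large $N$, there is a nonempty open subset of $\cV\cap\cB$ consisting of $N$-nondegenerate maps.
\end{proposition}

\begin{proof}
Constants denoted by $C$ in this proof do not depend on $N$.

\smallskip
\emph{A random perturbation.} Choose $r'\geq r+2$ such that $\cV$ contains a $C^{r'}$ ball about $f$. Put
\[
R=r'+10,\qquad \rho=e^{-\eps N/(R+5)} .
\]
Let $w_1,\dots,w_p$ be a maximal $\rho$-separated set, so that $p\leq C\rho^{-3}$. Near each $w_i$ we use a chart from a fixed finite atlas of volume preserving charts. Take $a\in\mathfrak{sl}(3,\R)$ and $b\in\R^3$ of norm at most $\rho^R$. By cutting off the vector potentials of a linear and of a constant vector field, we obtain a conservative diffeomorphism $\phi_{i,a,b}$, supported within $C\rho$ of $w_i$, with
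\[
\phi_{i,a,b}(x)=w_i+b+e^a(x-w_i)\qquad\text{when }d(x,w_i)\leq2\rho .
\]
Its $C^{r'}$ distance to the identity is at most $C\rho^{R-r'}$. Choose the $(a_i,b_i)$ independently and uniformly, and put
\[
G=f\circ\phi_{1,a_1,b_1}\circ\dots\circ\phi_{p,a_p,b_p}.
\]
For large $N$ we have $G\in\cV\cap\cB$, and the perturbations together move points by much less than $\rho$. So there is a ball $W_i$ of radius $C\rho$ about $w_i$ outside which $G$ does not depend on $(a_i,b_i)$.

\smallskip
\emph{A finite family of pairs.} Cut each standard pair of length at least $e^{-2\eps N}$ into $\lceil e^{\eps N}\rceil$ equal parts, and rescale each part to $[0,1]$. The $r$th derivatives of the resulting pairs are $O(e^{-\eps rN})$, and $\eps r>10\Lambda$. By Taylor's formula, this family contains a uniform $e^{-10\Lambda N}$-net with at most $e^{CN}$ elements.

For a pair $(\gamma,\xi)$ in the net, call $t\in[0,1]$ \emph{bad} if \eqref{slow} holds for $G$ with the right hand side multiplied by $4$. It suffices to find one $G$ for which the bad set has measure at most $\eps$ for every pair in the net. Indeed, both $|\xi_N|$ and $\|(DG^N)^{-1}\|$ are at least $e^{-\Lambda N}$. They change by much less than this when the pair moves by $e^{-10\Lambda N}$, or when $G$ is replaced by a sufficiently $C^1$ close map.

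Fix a pair in the net, and let $t_1,\dots,t_N$ be independent and uniform in $[0,1]$. Let $\mathcal E_l$ be the event that $t_1,\dots,t_l$ are all bad.

{\bf Claim:} $\PP(\mathcal E_l)\leq CN^2\rho\,\PP(\mathcal E_{l-1})$ for $1\leq l\leq N$.

Given the claim, the $N$th moment of the measure of the bad set is at most $(CN^2\rho)^N$. So this measure exceeds $\eps$ with probability at most $e^{-cN^2}$, for some $c>0$. Summing over the net proves the proposition.

\smallskip
\emph{Proof of the claim.} Let $n=\lceil4\eps N/\chi\rceil<N$, so that $G^n\gamma$ has length at least one. Write $x_j=G^j\gamma(t_l)$. Call $x_n$ \emph{isolated} if no ball $W_i$ contains both $x_n$ and one of the other points $G^j\gamma(t_{l'})$, with $l'\leq l$ and $0\leq j\leq N$.

For fixed $G,t_1,\dots,t_{l-1}$, the probability that $x_n$ is not isolated is at most $CN^2\rho$. For $l'<l$ this follows by cutting $G^n\gamma$ into arcs of a fixed small length and using bounded distortion. For $l'=l$ and $j\neq n$, cut the later of the curves $G^j\gamma$ and $G^n\gamma$ into such arcs. On each of them both velocities are nearly constant, and one is longer than the other by a factor at least $e^\chi$. So the two points are within $C\rho$ of each other only for a proportion $O(\rho)$ of the parameters.

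If $x_n$ is isolated, there is $i$ with $d(x_n,w_i)\leq\rho$ such that all the other points avoid $W_i$. Fix $i$, the numbers $t_1,\dots,t_l$, and all parameters other than $(a,b)=(a_i,b_i)$. Consider the event that $\mathcal E_{l-1}$ holds and that the earlier orbits and $x_0,\dots,x_{n-1}$ avoid $W_i$. It does not depend on $(a,b)$. On this event, neither do $x_n$ and $DG^n_{x_0}$.

Write $G=H_1\circ\phi_{i,a,b}\circ H_2$, and replace the variable $b$ by $y=\phi_{i,a,b}(H_2x_n)$. This change of variables has Jacobian one, and $y$ ranges in a ball of radius $2\rho^R$. Whether $x_{n+1},\dots,x_N$ avoid $W_i$ depends only on $y$. If they do, then
\[
DG^N_{x_0}=P\,e^a\,Q,
\]
where $P$ depends only on $y$, and $Q$ is fixed with $\|Q^{\pm1}\|\leq Ce^{\Lambda n}$. Let $v$ be a unit vector in the direction most contracted by $P$, and let $\zeta$ be the unit covector proportional to $\xi\circ Q^{-1}$. Then
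\[
|\xi_N|\geq\|P^{-1}\|\,\|Q\|^{-1}|\zeta(e^{-a}v)|,\qquad \|(DG^N)^{-1}\|\leq2\|P^{-1}\|\,\|Q^{-1}\| .
\]
So if $t_l$ is bad, then $|\zeta(e^{-a}v)|\leq Ce^{2\Lambda n-C_1\eps N}\leq e^{-\eps N}$.

Up to sign, the gradient of $a\mapsto\zeta(e^{-a}v)$ at $0$ is the traceless part of a rank one matrix of norm one, so it has norm at least $1/2$. For each $y$, the last inequality therefore holds for a proportion at most $Ce^{-\eps N}\rho^{-R}=C\rho^5$ of the values of $a$. We integrate over $y$ and sum over the $p\leq C\rho^{-3}$ choices of $i$. This gives a contribution of at most $C\rho^2\,\PP(\mathcal E_{l-1})$, and the claim follows.
\end{proof}

\section{Tempered points near the boundary of an invariant set}

In this section $g\in\cB$ is $N$-nondegenerate, with $N$ large in terms of $\cB$ and $\eps$. The sets $B$ and $K$ are as in Section \ref{preliminaries}. Given a neighborhood $\cN$ of $K$, let $\tau(x)\leq\infty$ be the first nonnegative multiple of $N$ at which the orbit of $x$ is outside $\cN$.

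\begin{proposition}\label{growth}
There are a neighborhood $\cN$ of $K$ and a constant $A$ with the following property. Let $\gamma$ be a unit curve, and let $\xi$ be a covector field along $\gamma$ that annihilates $E^u$. Suppose that $\gamma$ can be cut into at most $H$ arcs, each of which forms a standard pair with a constant multiple of $\xi$. Then the points $x$ at which $(x,\xi)$ is $(AH^{8\Lambda/\eps},\tau(x))$-tempered fill at least $9/10$ of the length of $\gamma$.
\end{proposition}

\begin{proof}
Probabilities refer to normalized length on $\gamma$. Put
\[
\psi(x)=\log\|Dg^N_{\vert E^{cs}_x}\|,\qquad\kappa=3\sqrt{C_0\eps},\qquad a=\frac2{\eps N}.
\]
We first show that $L_n$ usually grows almost as fast as $E^{cs}$. We then show that $E^{cs}$ is rarely contracted near $K$.

\smallskip
\emph{Step 1: iterating standard pairs.} Take a standard pair of length $\ell$ inside an unstable leaf. Cut it into $\lceil e^{\eps N}\rceil$ equal parts and apply $g^N$. Cut the images that are longer than $e^{-\eps N}$ into arcs of length between $e^{-\eps N}/2$ and $e^{-\eps N}$. Every resulting arc has length at least
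\begin{equation}\label{arclength}
\tfrac12\min\{e^{-\eps N},\ \ell e^{(\chi-\eps)N}\}.
\end{equation}

Parametrize one of these arcs by $[0,1]$ at constant speed. The $k$th derivatives of its first $N$ preimages, and of the original covector field in this parameter, are $O(e^{-\eps kN})$ for $1\leq k\leq r$. By the Leibniz rule, the $r$th derivatives of $\xi_N$ and of $(Dg^N)^{-1}$ are $O(N^re^{\Lambda N-\eps rN})$. Their norms lie between $e^{-\Lambda N}$ and $Ce^{\Lambda N}$. Applying Lemma \ref{whitney} to both, we cut the arc into at most $CN$ pieces. Each piece forms a standard pair with a multiple of $\xi_N$, and $\|(Dg^N)^{-1}\|$ varies on it by a bounded factor.

Repeating this construction gives increasing finite partitions $\cF_i$ of $\gamma$, whose atoms are mapped by $g^{iN}$ to standard pairs. Let $\ell_i$ be the length of the pair containing a given point at time $iN$, and let $V_i=e^{-\eps N}/\ell_i\geq1$. Then $\EE V_0\leq H$. By \eqref{arclength} and bounded distortion on each arc,
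\begin{equation}\label{drift}
\EE(V_{i+1}\mid\cF_i)\leq CN\,(1+e^{-\chi N/2}V_i),
\end{equation}
with $C$ independent of $N$. In particular $\EE V_i\leq 2CN+H$ for all $i$.

Let $b_i=1$ if $V_i>e^{\eps N}$, or if the atom of $\cF_{i+1}$, seen at time $iN$, lies in the set \eqref{slow}. Let $b_i=0$ otherwise. This function is $\cF_{i+1}$-measurable. By \eqref{duality}, for large $N$,
\begin{equation}\label{block}
\log\|Dg^N_{\vert L_{iN}}\|\geq\psi(g^{iN}x)-(C_1+1)\eps N-2\Lambda Nb_i .
\end{equation}

We claim that
\[
\EE(e^{b_i}V_{i+1}^a\mid\cF_i)\leq e^\kappa V_i^a .
\]
Note that $(2CN)^a\to1$ as $N\to\infty$. If $V_i>e^{\eps N}$, then \eqref{drift} and Jensen's inequality bound the left side by $e\,(2CN)^ae^{-2}V_i^a$. If $V_i\leq e^{\eps N}$, nondegeneracy gives $\PP(b_i=1\mid\cF_i)\leq C_0\eps$. The Cauchy--Schwarz and Jensen inequalities then bound the left side by $(2CN)^a(1+2\sqrt{C_0\eps})$. The claim holds in both cases.

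From now on constants may depend on $N$, $g$ and $B$. Iterating the claim and applying Markov's inequality, we get, for all $j,k,u\geq0$,
\begin{equation}\label{LD1}
\PP\Big(\sum_{j\leq i<j+k}b_i\geq2\kappa k+u\Big)\leq CH^ae^{-\kappa k-u}.
\end{equation}

\smallskip
\emph{Step 2: contraction is rare near $K$.} For $p\leq\infty$ consider the closed set
\[
\Gamma_p=\Big\{x:\ \sum_{i<k}\psi(g^{iN}x)\leq-\eps Nk\ \text{ for all integers }1\leq k\leq p\Big\}.
\]
The points of $\Gamma_\infty$ have two dimensional stable discs of uniform size, and these form an absolutely continuous lamination \cite{ABV, BP}.

The set $\Gamma_\infty\cap K$ has zero length in every unstable leaf. Suppose not, and let $x_0$ be a density point, in some leaf, of its intersection with $B$ or with $B'$. Say it is $B$. The stable discs of points of $B$ lie in $B$. So every unstable leaf passing near $x_0$ meets $B$ in a set of positive length. Almost all of these leaves must then lie in $B^u$. Hence $x_0\in U$, contrary to $x_0\in K$.

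Let $\cN_p$ be the closed $1/p$-neighborhood of $K$, and let $\Gamma_p^*$ be the closed $1/p$-neighborhood of $\Gamma_p\cap\cN_p$. The sets $\Gamma^*_p$ decrease to $\Gamma_\infty\cap K$. The length of the part of a unit curve lying in a closed set is an upper semicontinuous function on the compact space of unit curves. So we can fix $p$ such that $\Gamma_p^*$ occupies a proportion at most $\eps$ of every unit curve. Put $\cN=\cN_p$, and let $b'_i$ be the indicator function of the event $g^{iN}x\in\Gamma_p\cap\cN$.

Choose $q$ with $2e^{-\chi qN}<1/p$. For $i$ in a fixed residue class modulo $q$, cut $g^{iN}\gamma$ into unit curves in a nested way. If the preimage of a piece of time $(i+q)N$ meets $\Gamma_p\cap\cN$ at time $iN$, then it lies in $\Gamma_p^*$. This has conditional probability at most $C_0\eps$, given the piece of time $iN$. H\"older's inequality over the $q$ residue classes gives
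\[
\EE\exp\Big(\frac1q\sum_{j\leq i<j+k}b_i'\Big)\leq(1+2C_0\eps)^{k/q+1},
\]
and therefore
\begin{equation}\label{LD2}
\PP\Big(\sum_{j\leq i<j+k}b'_i\geq2\kappa k+u\Big)\leq2e^{-(\kappa k+u)/q}.
\end{equation}

\smallskip
\emph{Step 3: conclusion.} Apply \eqref{LD1} and \eqref{LD2} with $u=\kappa j+a\log H+C$, where $C$ is large, and sum over $j$ and $k$. With probability at least $9/10$ we have, for all $j$ and $k$,
\begin{equation}\label{count}
\sum_{j\leq i<j+k}(b_i+b_i')\leq4\kappa(j+k)+2a\log H+2C .
\end{equation}

Suppose that $(j+k)N\leq\tau(x)$, and run through the indices from $j$ to $j+k$. If $b_i'=1$, advance by one. If $b'_i=0$, then $g^{iN}x\notin\Gamma_p$, and we can advance by at most $p$ indices over which the average of $\psi$ exceeds $-\eps N$. This shows that
\[
\sum_{j\leq i<j+k}\psi(g^{iN}x)\geq-\eps Nk-\Lambda N\sum_{j\leq i<j+k}b_i'-p\Lambda N .
\]
Combining this with \eqref{block} and \eqref{count}, we obtain
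\[
\log\|Dg^{kN}_{\vert L_{jN}}\|\geq-\big((C_1+2)\eps+8\Lambda\kappa\big)N(j+k)-\frac{8\Lambda}\eps\log H-C .
\]
For small $\eps$ we have $(C_1+2)\eps+8\Lambda\kappa\leq\chi/1000$. Passing to times that are not multiples of $N$ only changes the constant, so \eqref{tempered} follows.
\end{proof}

\section{Stable curves that meet the same unstable leaf}

In this section we prove Theorem \ref{hopf}. Nondegeneracy is not assumed. Countably many sets of the form \eqref{defB} suffice to distinguish Birkhoff averages, so we may work with a single $B$.

By the theorems of Lebesgue and Egorov, $B\cap\{\lambda^s<\lambda^c\}$ is, up to a null set, an increasing union of compact sets $P^*$ with the following property. Each $P^*$ lies in $P\cap B$ for some block $P$, and the density of $P\cap B$ in small balls centered on $P^*$ tends to one uniformly. By the ergodic theorem, almost every point of $B\cap\{\lambda^s<\lambda^c\}$ is regular and visits these sets with frequencies that tend to one. Call such points \emph{typical}, and do the same for $B'$.

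\begin{lemma}\label{balls}
Let $x\in B$ be typical and let $z\in W^{ss}(x)$. Put
\[
\rho_{n,j}=e^j\,\|Dg^{-n}_{\vert E^u_z}\| .
\]
There are $c_0>0$ and, for large $n$, sets $J_n$ containing at least three quarters of the integers in $[1,\chi n/4]$, with the following property. The density of $B$ in the ball of radius $c_0\rho_{n,j}$ about $g^{-n}z$ tends to one as $n\to\infty$, uniformly in $j\in J_n$.
\end{lemma}

Nothing is known about the past of $z$, so the forward image of this ball may be very thin and strongly folded. We control its shape by comparing it with a holomorphic map.

\begin{proof}
Write $x_i=g^ix$, $z_i=g^iz$ and $\rho_j=\rho_{n,j}$. The exponents below are those of $x$.

\smallskip
\emph{Step 1: a holomorphic model.} At each $z_i$ take an exponential chart with coordinates $(y,t)\in\R^2\times\R$, isometric on $E^{cs}$ and on $E^u$. In these charts $g$ has linear part $(y,t)\mapsto(A_iy,\mu_it)$, where
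\[
|\mu_i|\geq e^\chi,\qquad\|A_i\|\leq e^{-\chi}|\mu_i| .
\]
Let $p_i:\C^3\to\C^3$ be the Taylor polynomial of $g$ at $z_i$, of a large degree $q$ to be chosen in Step 4.

On a ball of fixed small radius, $p_i$ preserves the vertical cone of slope one, and its inverse preserves the horizontal cone of slope one. Start at time $-n$ with a vertical complex disc $\{y\}\times\{|t|\leq\delta\}$, and apply the graph transforms of $p_{-n},p_{-n+1},\dots$. At time $i$ we obtain the graph of a $1$-Lipschitz function $t\mapsto\Phi_i(y,t)$, and $\Phi_i$ is holomorphic in $(y,t)$. The construction continues as long as $Y_i(y)=\Phi_i(y,0)$ stays small.

The point of the $i$th graph that is mapped to height zero has height $O(|Y_i|^2)$. Therefore
\begin{equation}\label{recursion}
Y_{i+1}=A_iY_i+O(|Y_i|^2),\qquad Y_{-n}(y)=y .
\end{equation}
In particular $Y_i(0)=0$, $DY_i(0)=A_{i-1}\cdots A_{-n}$, and
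\[
e^{-2\Lambda}|Y_i|\leq|Y_{i+1}|\leq e^{2\Lambda}|Y_i| .
\]
For $0\leq j\leq\chi n/4$, let $w_i(j)$ be the maximum of $|Y_i|$ on the complex ball $|y|\leq\rho_j$. By \eqref{recursion} and induction, for large $n$ and $-n\leq i\leq0$,
\begin{equation}\label{past}
w_i(j)\leq\rho_j\prod_{l=-n}^{i-1}e^{-3\chi/4}|\mu_l|\leq e^{-\chi n/2}.
\end{equation}

\smallskip
\emph{Step 2: a stopping time.} Fix $\lambda=\lambda^s+\theta$, where
\[
0<\theta<\tfrac12\min\{\lambda^c-\lambda^s,\ \alpha|\lambda^s|,\ |\lambda^s|\}.
\]
Let $k_j$ be the first $k\geq0$ with $w_k(j)\geq e^{\lambda k}$. There are $c,C>0$, independent of $q$, such that for large $n$
\begin{equation}\label{stopping}
cn\leq k_j\leq Cn,\qquad w_i(j)\leq e^{-cn}\quad\text{for }-n\leq i\leq k_j .
\end{equation}
The lower bound on $k_j$ and the bound on $w_i(j)$ follow from \eqref{past}, since $\lambda<0$. For the upper bound, note that the Jacobians on $E^{cs}$ along the orbits of $z$ and $x$ are comparable. Cauchy's inequality then gives
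\[
w_k(j)\geq\rho_j\|DY_k(0)\|\geq e^{-2\Lambda n}\,e^{(\lambda^s+\lambda^c-o(1))k/2},
\]
and $(\lambda^s+\lambda^c)/2>\lambda$.

The sequence $k_j$ is nonincreasing in $j$. It takes each value a bounded number of times. Indeed, suppose that $k_j=k_{j'}=k$ with $j<j'$. Then $w_{k-1}(j)$ and $w_{k-1}(j')$ are both comparable to $e^{\lambda k}$, while their ratio is at least $e^{j'-j}$ by the Schwarz lemma.

Choose a large constant $D_0$, and a set $P^*$ that $x$ visits with frequency close to one. By \eqref{stopping}, for large $n$ the set
\[
J_n=\{1\leq j\leq\chi n/4:\ k_{j-1}-k_j\leq D_0,\ x_{k_j}\in P^*\}
\]
contains at least three quarters of the indices.

\smallskip
\emph{Step 3: the limit shape.} It suffices to prove that any sequence $n\to\infty$, $j\in J_n$, has a subsequence along which the density tends to one. Write $k=k_j$ and $w=e^{\lambda k}$. The holomorphic maps
\[
(y,t)\mapsto\big(w^{-1}\Phi_k(\rho_jy,wt),\ t\big),\qquad|y|<1,\ |t|<2,
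\]
are uniformly bounded. Pass to a subsequence along which they converge to a map $(\Phi_\infty(y,t),t)$, the charts converge, and $x_k\to x_\infty\in P^*$.

Since $k_{j-1}-k_j\leq D_0$, the ratio $w_k(j-1)/w$ is bounded below. So $\Phi_\infty(\cdot,0)$ is not identically zero. It vanishes at the origin, so it is not constant.

We claim that $\Phi_\infty(\cdot,0)$ takes its values in the line $E^c_{x_\infty}$. We have $d(x_i,z_i)\leq e^{(\lambda^s+o(1))i}$, and $E^{cs}$ is $\alpha$-H\"older. So, in suitable frames, $A_i$ differs from $Dg_{\vert E^{cs}_{x_i}}$ by at most $e^{(\alpha\lambda^s+o(1))i}$. As $|Y_i|\leq e^{\lambda i}$ for $0\leq i<k$, the choice of $\theta$ turns \eqref{recursion} into
\[
Y_{i+1}=Dg_{\vert E^{cs}_{x_i}}Y_i+O(e^{\lambda^si}).
\]
Because $x$ is regular, the $E^s_{x_k}$ component of $Y_k$ is at most $e^{(\lambda^s+o(1))k}=o(w)$. This proves the claim. Also $d(x_k,z_k)=o(w)$.

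The limit map is real analytic. At $t=0$ it moves along $E^c$ as $y$ varies, and its last coordinate is $t$. So its projection along $E^s_{x_\infty}$ has rank two at almost every real point.

\smallskip
\emph{Step 4: return to $g$.} For $(y,t)\in[-1,1]^3$, let $\Theta(y,t)$ be the point of the vertical disc over $\rho_jy/3$, at time $-n$, whose model orbit has height $wt$ at time $k$. This is an embedding with bounded derivative.

By \eqref{stopping}, these model orbits stay within $O(e^{-cn})$ of the origin. There, $p_i$ and $g$ differ by $O(e^{-cqn})$ in $C^1$. Over the $n+k\leq(C+1)n$ steps, errors are amplified by at most $e^{C'n}$, with $C'$ independent of $q$. We now fix $q$ so large that the $C^1$ distance between $g^{n+k}\circ\Theta$ and its model is $o(w)$.

Lemma \ref{density} then applies to $g^{n+k}\circ\Theta$. Since $B$ is invariant, the measure of $\Theta^{-1}(B')$ tends to zero. Since $B=B^u$ up to a null set, we can choose $t$ so that $B^u$ occupies a proportion $1-o(1)$ of the surface $\Theta(\cdot,t)$.

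This surface is a graph of slope at most one over a square of side $2\rho_j/3$. It passes within $o(\rho_j)$ of the origin, because the vertical expansion along the model orbits is $(1+o(1))\prod|\mu_i|$. Unstable leaves are almost vertical near the origin. So, for a small constant $c_0$, every unstable plaque through the ball of radius $c_0\rho_j$ crosses the surface. The set $B^u$ is a union of leaves and the holonomies have bounded Jacobian. Hence $B^u$ has density $1-o(1)$ in the ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hopf}]
Suppose that $x\in B$ and $x'\in B'$ are typical, and that $z\in W^{ss}(x)$ and $z'\in W^{ss}(x')$ lie on the same unstable leaf. Apply Lemma \ref{balls} to $z$ and $B$, and to $z'$ and $B'$. For large $n$, the two sets of indices have a common element $j\geq\chi n/10$.

By bounded distortion the two radii are comparable, and
\[
d(g^{-n}z,g^{-n}z')\leq C\rho_{n,0}=o(\rho_{n,j}).
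\]
So the intersection of the two balls occupies a definite proportion of each. But $B$ has density tending to one in the first ball, and $B'$ has density tending to one in the second. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

Stable ergodicity is open by definition. By Proposition \ref{dense}, it is enough to prove that every $N$-nondegenerate $g\in\cB$ is ergodic when $N$ is large. Suppose that such a $g$ is not ergodic, and choose $B$ with $K\neq\emptyset$. Let $\cN$ be given by Proposition \ref{growth} and $\cR$ by Theorem \ref{hopf}.

The set $B\cap U'$ is null, and the stable curve of a point of $B$ lies in $B$. So, after removing a null set from $\cR$, we may assume that the points of $\cR\cap B$ and their stable curves avoid the open set $U'$. In the same way, the points of $\cR\cap B'$ and their stable curves avoid $U$. We also assume that the points of $\cR$ are regular.

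Fix a unit curve $X\subset K$ in the interior of a foliation box, and let $\pi$ be the projection along the plaques onto a planar transversal. As $X$ lies in the supports of both $m_{\vert B}$ and $m_{\vert B'}$, there are unit curves $X_j\to X$ and $X'_j\to X$ such that almost every point of $X_j$ is in $\cR\cap B$ and almost every point of $X_j'$ is in $\cR\cap B'$. We parametrize all these curves by $[0,1]$ at constant speed.

Along each curve take the unit covector field that annihilates its tangent and a fixed transverse coordinate direction. These fields can be cut into a bounded number of standard pairs. By Proposition \ref{growth}, there are a constant $A_1$ and sets $T_j\subset[0,1]$ of measure at least $4/5$ such that, for $t\in T_j$, the points $X_j(t)\in\cR\cap B$ and $X_j'(t)\in\cR\cap B'$ are $(A_1,\tau)$-tempered, where $\tau$ is the exit time of the point.

Let $\sigma_{j,t}$ and $\sigma'_{j,t}$ be the curves through these points given by Lemma \ref{curves}. We decrease their common length so that their iterates up to time $\tau$ are shorter than the distance from $K$ to $M\setminus\cN$, and so that $\pi$ is injective on any curve with the bounds of that lemma.

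\begin{lemma}\label{disjoint}
For $t,t'\in T_j$, the curves $\pi\sigma_{j,t}$ and $\pi\sigma'_{j,t'}$ are disjoint.
\end{lemma}

\begin{proof}
Let $x=X_j(t)$. If $\tau=\tau(x)$ is finite, then $g^\tau\sigma_{j,t}$ is connected and misses $K$. As $x\notin U'$, it follows that $\sigma_{j,t}\subset U$. If $\tau=\infty$, then $\lambda^c(x)\geq-\chi/1000$, so $\lambda^s(x)<\lambda^c(x)$ and $\sigma_{j,t}\subset W^{ss}(x)$.

In the same way, $\sigma'_{j,t'}$ lies either in $U'$ or in the stable curve of a point of $\cR\cap B'$. If one of the two curves lies in $U$ or $U'$, no leaf meets both, because these sets are unions of leaves. In the remaining case no leaf meets both by Theorem \ref{hopf}.
\end{proof}

\begin{lemma}\label{integrable}
There are a set $T\subset[0,1]$ of measure at least $1/2$, and unstable plaques $\hat X$ arbitrarily close to the plaque of $X$ but distinct from it, with the following property. For every $t\in T$, the point $X(t)$ is $(A_1,\infty)$-tempered and its curve $\sigma_t$ meets $\hat X$.
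\end{lemma}

\begin{proof}
The pairs $(t,t')$ that belong to $T_j\times T_j$ for infinitely many $j$ form a set of measure at least $16/25$. Fix such a pair. Since $X\subset K$, the exit times along $X_j$ and $X_j'$ tend to infinity. So $X(t)$ and $X(t')$ are $(A_1,\infty)$-tempered.

By compactness and the uniqueness in Lemma \ref{curves}, we can pass to a subsequence and choose orientations so that $\sigma_{j,t}$ and $\sigma'_{j,t}$ both converge to $\sigma_t$, and likewise for $t'$. The curves $\pi\sigma_{j,t}$ and $\pi\sigma_{j,t'}$ have the same midpoint $\pi(X_j)$, and the primed curves have the same midpoint $\pi(X_j')$. By Lemmas \ref{disjoint} and \ref{tripod}, $\pi\sigma_{t'}(s)$ lies on $\pi\sigma_t$ for all small $s$.

By Fubini's theorem, there is $t'$ for which this holds for a set of $t$ of measure at least $16/25$. If $s_0$ is small enough, it holds for all $0<s\leq s_0$ and all $t$ in a set $T$ of measure at least $1/2$. Take for $\hat X$ the plaque through $\sigma_{t'}(s)$.
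\end{proof}

We finish by showing that Lemma \ref{integrable} contradicts Proposition \ref{growth}. Take a smooth chart in which $X$ is a segment of the vertical axis. Then $\hat X$ is the graph of a function $t\mapsto\Delta(t)\in\R^2$, with derivatives bounded independently of $\hat X$. Let $\eta=\max|\Delta|$, which is as small as we please. The H\"older property of the holonomies gives $\min|\Delta|\geq\eta^{2/\alpha}$, and interpolation gives $|\Delta'|\leq C\eta^{1/2}$.

Let $\xi(t)$ be the covector obtained by rotating $\Delta(t)$ through a right angle. It annihilates $E^u$ and $\Delta(t)$. Cut $X$ into $\lceil\eta^{-\eps^2}\rceil$ equal arcs and rescale each of them to $[0,1]$. The $r$th derivative of $\xi$ becomes $O(\eta^{\eps^2r})$, which is smaller than $\min|\xi|$ because $\eps^2r\geq1/\eps>2/\alpha$. By Lemma \ref{whitney}, for small $\eta$ we can cut $X$ into at most $H=\eta^{-2\eps^2}$ standard pairs.

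Let $n=\lfloor|\log\eta|/(4\Lambda)\rfloor$. Since $X\subset K$, we have $\tau=\infty$ on $X$. Proposition \ref{growth} shows that, on at least $9/10$ of $X$, the line $L_0=\ker\xi\cap E^{cs}$ satisfies
\begin{equation}\label{lower}
\|Dg^n_{\vert L_0}\|\geq A^{-1}\eta^{16\Lambda\eps}e^{-\chi n/1000}\geq C^{-1}e^{-\chi n/4},
\end{equation}
where we used that $\eps$ is small.

On the other hand, let $t\in T$. The curve $\sigma_t$ is uniformly transverse to $E^u$, has Lipschitz derivative, and meets $\hat X$. The intersection point is therefore within $C|\Delta(t)|$ of $X(t)$. Since $|\Delta'|\leq C\eta^{1/2}$, the directions of $\Delta(t)$ and of the tangent to $\sigma_t$ at $X(t)$ agree modulo $E^u$ up to an angle $O(\eta^{1/2})$. By Lemma \ref{curves},
\[
\|Dg^n_{\vert L_0}\|\leq Ce^{-\chi n/2}+C\eta^{1/2}e^{\Lambda n}\leq C e^{-\chi n/2}.
\]
The constants do not depend on $\eta$, and $T$ has measure at least $1/2$. For small $\eta$ this contradicts \eqref{lower}. Hence $g$ is ergodic, and Theorem \ref{main} is proved.

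\end{document}
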